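# Diffusive Limit of Eigenvalue Trajectories in Non-Hermitian Brownian Motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the entries of a matrix perform independent complex Brownian motions, its eigenvalues move at rates set by the eigenvector overlaps, which are heavy-tailed and fluctuate rapidly. We find the large-$N$ limit of this motion for general bounded initial matrices. Starting from the Kac–Rice joint distribution of an eigenvalue and its eigenvector, we prove that the overlap self-averages along every bulk trajectory over any time longer than $N^{-1+\alpha}$. Distinct eigenvalues, even nearest neighbors, therefore converge to independent diffusions with an explicit coefficient, and these never reach the spectral edge. For the stationary Ginibre ensemble this establishes the Brownian limit anticipated by Bourgade and Dubach and extends it to macroscopic times.

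---

Dyson's Brownian motion [1] is a basic tool of Hermitian random matrix theory, largely because its eigenvalues obey a closed system of equations. Its non-Hermitian counterpart is $J_t=A+B_t$, where $A$ is a fixed $N\times N$ matrix and the entries of $B_t$ are independent complex Brownian motions of variance $t/N$. Here the eigenvalues cannot be separated from the eigenvectors [2]. Let $P_i$ be the spectral projector of the eigenvalue $z_i$, and let $\mathcal O_{ij}=\mathrm{Tr}\,P_iP_j^\dagger$ be the overlap matrix of Chalker and Mehlig [3]. For $t>0$ the eigenvalues never collide, and they are continuous martingales with brackets [4,5]

$$d[z_i,\bar z_j]=\frac{\mathcal O_{ij}}{N}\,dt,\qquad d[z_i,z_j]=0. \tag{1}$$

Much is known at a fixed time. For Ginibre matrices $\mathcal O_{ii}/N$ has an inverse gamma limit law with infinite variance [4,6], which is universal [7]. Bounds of the correct order hold for general $A$ [8,9]. There are also dynamical results for the unlabelled spectrum, including space-time fluctuations of linear statistics [10] and microscopic parametric correlations [11].

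These results do not determine the path of an individual eigenvalue. The closest work is that of Bourgade and Dubach [4]. They computed the mean squared displacement in the stationary Ginibre process and anticipated that rescaled trajectories become independent Brownian motions. To our knowledge this has remained open. It requires a law of large numbers for $\int\mathcal O_{ii}\,dt$, where the label $i$ is carried by continuity through the whole matrix path.

This Letter proves that law of large numbers and identifies the limiting motion. We use the Kac–Rice representation of eigenpairs introduced by Fyodorov [12], which Akemann, Fyodorov and Savin [13] used to obtain overlap statistics from the joint distribution of an eigenvalue and its eigenvector. We combine it with the forward–backward martingale decomposition of Lyons and Zheng [14], in the spirit of the tagged-particle theory of Kipnis and Varadhan [15].

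*Main results.*— Write $\mathrm{tr}=N^{-1}\mathrm{Tr}$. Assume that $\|A\|$ is bounded in $N$ and that $A$ converges in $*$-moments to an operator $a$ in a von Neumann algebra with tracial state $\varphi$. Every bounded sequence has such a subsequence. Put $a_z=a-z$ and define the bulk as the open set

$$\mathcal B=\{(t,z):\ t>0,\ \varphi[(a_z^\dagger a_z)^{-1}]>1/t\},$$

where the value $+\infty$ is allowed. Its section at time $t$ is $\mathcal B_t$. On $\mathcal B$ define $w=w(t,z)>0$ by

$$\varphi(h)=\frac1t,\qquad h=(a_z^\dagger a_z+w)^{-1},\qquad \tilde h=(a_za_z^\dagger+w)^{-1}, \tag{2}$$

and set

$$\pi\rho=w\,\varphi(h\tilde h)+\frac{|\varphi(a_zh^2)|^2}{\varphi(h^2)},\qquad D=\frac{w}{\pi t^2\rho}. \tag{3}$$

These functions are smooth and positive on $\mathcal B$. For each $t>0$ the empirical spectral measure of $J_t$ converges almost surely to a Brown measure $\mu_t$ [16], whose density on $\mathcal B_t$ is $\rho$ [17,18].

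Let $q_i=N/\mathcal O_{ii}$. For a function $F(q)$ define

$$\bar F(t,z)=\int_0^\infty F(q)\,p(q)\,dq,\qquad p(q)=D^2q\,e^{-Dq}.$$

In particular, $F=1/q$ gives $\bar F=D$.

**Theorem 1.** *Let $\chi:\mathcal B\to[0,1]$ be smooth with compact support. Let $F$ be either $1/q$ or a bounded smooth function on $(0,\infty)$. Fix $\alpha\in(0,1)$ and $\delta,m>0$. For large $N$, with probability at least $1-N^{-m}$,*

$$\Big|\int_I\chi(t,z_i(t))\,\big[F(q_i(t))-\bar F(t,z_i(t))\big]\,dt\Big|\le\delta|I| \tag{4}$$

*holds simultaneously for all $i$ and all intervals $I$ with $|I|\ge N^{-1+\alpha}$.*

Thus each bulk eigenvalue samples the whole inverse gamma law, and its time-averaged diffusivity is $D$. Let $W$ be a complex Brownian motion with $\mathbb E|W_t|^2=t$, and consider

$$dZ_t=\sqrt{D(t,Z_t)}\;dW_t. \tag{5}$$

**Theorem 2.** *Fix $t_0>0$ and $k\ge1$. Select distinct eigenvalues $z_1,\dots,z_k$ of $J_{t_0}$ by any rule independent of the later increments of $B$. Suppose that their positions converge jointly in law to $(\zeta_1,\dots,\zeta_k)\in\mathcal B_{t_0}^k$, where the $\zeta_j$ may coincide.*

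*(a) Solutions of (5) started in $\mathcal B$ almost surely never leave $\mathcal B$. The $k$ trajectories converge in law, locally uniformly on $[t_0,\infty)$, to solutions of (5) started at $\zeta_j$. The driving Brownian motions are independent of each other and of the starting points.*

*(b) If $N^{-1+\alpha}\le\tau\to0$, the processes*

$$s\mapsto\frac{z_j(t_0+\tau s)-z_j(t_0)}{\sqrt{\tau D(t_0,z_j(t_0))}}$$

*converge in law to independent copies of $W$.*

*(c) For $k=1$, both statements also hold for a uniformly chosen eigenvalue conditioned on $z_1(t_0)=\zeta\in\mathcal B_{t_0}$, provided the mean eigenvalue density at $\zeta$ is at least $N^{-C}$ for some $C$. This proviso holds for $A=0$.*

**Theorem 3.** *The empirical measure $N^{-1}\sum_i\delta_{z_i(\cdot)}$ on $C((0,\infty),\mathbb C)$ converges in probability to the law of the solution of (5) whose one-time distributions are $\mu_t$.*

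*Two examples.*— For $A=0$ one has $w=t-|z|^2$, $\rho=1/(\pi t)$ and $D=1-|z|^2/t$. The stationary Ginibre process of Ref. [4] is $e^{-s/2}B_{e^s}$. Its eigenvalues therefore converge to independent solutions of

$$dZ=-\tfrac12Z\,ds+\sqrt{1-|Z|^2}\;dW \tag{6}$$

in the unit disk.

If $A$ is a nilpotent Jordan block, then $a$ is a Haar unitary. The bulk is $1-t<|z|^2<1+t$, and

$$\rho=\frac{S-1}{\pi tS},\qquad D=\frac{S\,(S-1-|z|^2)}{t\,(S-1)},\qquad S=\sqrt{t^2+4|z|^2}. \tag{7}$$

All eigenvalues start at the origin, yet in the limit they lie near the unit circle at any small positive time. This is why Theorem 3 excludes $t=0$.

*Self-averaging of the overlap.*— Let $z$ be an eigenvalue with unit right eigenvector $v$, projector $P$ and overlap $\mathcal O$. Put $Y=J_t-z$ and

$$H=(Y^\dagger Y+\epsilon^2)^{-1},\qquad \tilde H=(YY^\dagger+\epsilon^2)^{-1}.$$

The proof rests on an exact formula for the divergence of a vector field on matrix space:

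$$\frac1N\,\mathrm{div}\,(P^\dagger\tilde HY)=\mathrm{tr}\,H-\frac{\mathcal O}{N}\,v^\dagger\tilde Hv. \tag{8}$$

The Kac–Rice formula shows that $v$ is essentially Gaussian conditionally on a rank-one modification of $Y$. It follows that $\mathrm{tr}\,H$ and $v^\dagger\tilde Hv$ concentrate once $\epsilon$ is well above $1/N$, with ratio $D$. The right-hand side of (8) is then proportional to $D-\mathcal O/N$.

The time integral of the left-hand side is, up to a small drift, the difference of a forward and a backward martingale. Over a time $\tau\gg\epsilon$ both are negligible. The Supplemental Material carries out this argument, and the End Matter deduces Theorems 2 and 3.

*Discussion.*— Although the eigenvalue equations are not closed at finite $N$, they become closed and decouple in the limit. The eigenvectors enter only through the deterministic coefficient $D$. Equation (5) also couples the Brown measures $\mu_t$ by a Markov martingale, giving a particle description of the density evolution studied in Ref. [2].

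The theorems do not cover times of order $1/N$, trajectories started at the spectral edge, or the real, complex symmetric and self-dual classes. For complex symmetric matrices, the joint distribution of Ref. [13] is the natural starting point.

## End Matter

### Appendix: The limiting diffusion

We use Theorem 1 and one further estimate, proved in Sec. S-II D. Write $\chi_j=\chi(t,z_j(t))$. For eigenvalues selected as in Theorem 2 and $N^{-1+\alpha}\le\tau\le C$,

$$\sup_{s\le\tau}\Big|\int_{t_0}^{t_0+s}\!\chi_j\Big(\frac{\mathcal O_{jj}}N-D\Big)dt\Big|=o(\tau),\qquad \int_{t_0}^{t_0+\tau}\!\chi_j\chi_l\frac{|\mathcal O_{jl}|}{N}\,dt=o(\tau)\quad(j\ne l) \tag{A1}$$

in probability. The first relation is Theorem 1 with $\alpha/2$ in place of $\alpha$. Shorter intervals contribute $O(N^{-1+\alpha/2})$ by positivity.

*The Brown measure.* The measure $\mu_t$ is the weak limit of $\pi^{-1}\partial\bar\partial U_\epsilon$ as $\epsilon\downarrow0$, where [17]

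$$U_\epsilon=\varphi\log(a_z^\dagger a_z+\omega^2)-\frac{(\omega-\epsilon)^2}{t},\qquad \omega=\epsilon+t\omega\,\varphi[(a_z^\dagger a_z+\omega^2)^{-1}]>0.$$

We recall why the bulk carries all the mass; compare Ref. [18]. With $\omega^2$ in place of $w$ in $h$ and $\tilde h$, differentiation and Cauchy–Schwarz give

$$\partial\bar\partial U_\epsilon=\omega^2\varphi(h\tilde h)+\frac{|\varphi(a_zh^2)|^2}{\varphi(h^2)+\epsilon/(2t\omega^3)}\le\varphi(h)\le\frac1t .$$

On $\mathcal B_t$ this tends to $\pi\rho$. Where $\varphi[(a_z^\dagger a_z)^{-1}]<1/t$, the ratio $\epsilon/\omega$ stays bounded below and $\omega^2\varphi(h^2)\to0$, so it tends to zero. The remaining level set has zero area for all but countably many $t$. At all other times, which we call regular, $\mu_t(\mathcal B_t)=1$.

*A drift inequality.* Extend $w$ by zero outside $\mathcal B$. By monotonicity in (2), $w$ is continuous and $w\le t$. It vanishes for $|z|\ge\|a\|+\sqrt t$.

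Put $M=a_z^\dagger a_z+w$ and use subscripts for derivatives. Differentiating (2) gives

$$w_t=\frac1{t^2\varphi(h^2)},\qquad w_z=\frac{\varphi(a_z^\dagger h^2)}{\varphi(h^2)},$$

$$(1+w_{z\bar z})\,\varphi(h^2)=\varphi(hM_zhM_z^\dagger h)+\varphi(hM_z^\dagger hM_zh)\ge0 .$$

By (3), $\pi\rho\ge\varphi(h^2)|w_z|^2$, so $D|w_z|^2/w^2\le w_t/w$. Together with $w_{z\bar z}\ge-1$ this yields

$$(\partial_t+D\,\partial\bar\partial)\log w\ \ge\ -\frac1{\pi t^2\rho}. \tag{A2}$$

*Localized convergence.* Fix $T>t_0$. The set $\mathcal K_n=\{t_0\le t\le T,\ w\ge1/n\}$ is compact in $\mathcal B$. Choose a smooth positive function $\sigma_n$ that equals $\sqrt D$ on $\mathcal K_n$ and is constant outside a compact set.

Follow the $k$ eigenvalues until one of them has $w\le1/n$. From then on, continue each by $d\hat z_j=\sigma_n\,dW_j$ with fresh independent Brownian motions. By (A1), with $\chi=1$ on $\mathcal K_n$, these continuous martingales satisfy

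$$[\hat z_j,\hat z_l]=0,\qquad [\hat z_j,\bar{\hat z}_l]-\delta_{jl}\int\sigma_n^2(t,\hat z_j)\,dt\to0$$

uniformly in probability. Continuous martingales with such brackets and convergent initial laws converge to the solution of the corresponding martingale problem, provided it is well posed [19, Thm. 7.4.1]. It is well posed here because $\sigma_n$ is Lipschitz. Thus $\hat z_j$ converges to the solution of $dZ_j=\sigma_n\,dW_j$ with independent $W_j$.

*The edge is not reached.* Apply this to one uniformly chosen eigenvalue, starting at a regular time $t_1$. Let $Z$ solve (5) with initial law $\mu_{t_1}$, killed on leaving $\mathcal B$. Staying in $\{w>1/n\}$ is an open condition on paths. The portmanteau theorem, followed by $n\to\infty$, therefore shows that the killed process has density at most $\rho$ at every time.

Let $\theta_n$ be the first time at which $w(t,Z_t)\le1/n$, and let $\mathcal E=\{w(t_1,Z_{t_1})>c\}$ with $1/n<c<1$. Itô's formula and (A2) give

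$$\mathbb E\big[1_{\mathcal E}\log w(\theta_n\wedge T,Z_{\theta_n\wedge T})\big]\ge\log c-\int_{t_1}^T\frac{\mathrm{area}(\mathcal B_t)}{\pi t^2}\,dt .$$

Since $w\le T$, it follows that $\mathbb P(\mathcal E,\ \theta_n\le T)=O(1/\log n)$. Hence there is no exit from Lebesgue-almost every starting point in $\mathcal B_{t_1}$.

Now start from any $(t_0,\zeta)\in\mathcal B$. The coefficient $D$ is smooth and positive, so the killed process has an absolutely continuous law at each $t_1>t_0$. It therefore cannot exit after a regular time $t_1$. Letting $t_1\downarrow t_0$ shows that it never exits.

*Proof of Theorems 2(a), 2(b) and 3.* Since the edge is not reached, letting $n\to\infty$ in the localized convergence proves Theorem 2(a).

In part (b), the eigenvalues move by $o(1)$ during a time $O(\tau)$, by part (a). The brackets of the rescaled processes therefore converge to $\delta_{jl}s$ by (A1), and the same martingale limit theorem applies.

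For Theorem 3, apply part (a) to a uniformly chosen pair at an arbitrarily small regular time. The starting points converge to $\mu_{t_0}\otimes\mu_{t_0}$, so the limiting paths are independent and identically distributed. Hence the empirical average of any bounded continuous path functional has a convergent mean and a vanishing variance. ∎

## Supplemental Material

The first section derives fixed-time estimates from the Kac–Rice formula. The second converts them into time averages and proves Theorem 1, the second relation in (A1), and Theorem 2(c).

Fix a compact set $\mathcal K\subset\mathcal B$ and put $\epsilon=N^{-1+\alpha/4}$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-m})$ for every $m$. We write $\xi\prec\eta$ if $|\xi|\le N^\kappa\eta$ w.o.p. for every $\kappa>0$.

Estimates concerning an eigenvalue $z$ are asserted on the event $(t,z)\in\mathcal K$ and are uniform in $t$. The symbol $o(1)$ denotes a deterministic error bound. We use the standard facts that $\|J_t\|\le C$ w.o.p. and that $\|J_t\|$ has bounded moments.

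### S-I. Kac–Rice representation and eigenvector estimates

#### A. Resampling a column or a row

Fix $t$ and choose an eigenvalue $z$ of $J_t$ uniformly. Let $v$ and $u$ be its unit right and left eigenvectors, with uniform phases. Put $A_z=A-z$ and $Y=J_t-z$. Then

$$Yv=0,\qquad Y^\dagger u=0,\qquad q=N|u^\dagger v|^2 .$$

The Kac–Rice formula [12,13], equivalently the Jacobian of the partial Schur decomposition [6], states that $(z,v,Y)$ has law proportional to

$$\delta(Yv)\,|\det Y'|^2\,e^{-\frac Nt\|Y-A_z\|_F^2}\,d^2z\,dv\,dY. \tag{S1}$$

Here $dv$ is the uniform measure on the sphere and $Y'$ is the compression of $Y$ to $v^\perp$.

The delta function fixes one column. Restore it by setting $\hat Y=Y+yv^\dagger$, where $y$ is a fresh Gaussian vector with mean $A_zv$ and covariance $t/N$. Then $Y=\hat Y(1-vv^\dagger)$ and $\det Y'=v^\dagger\mathrm{adj}(\hat Y)v$. The Gaussian weight of $\hat Y$ does not involve $v$. Hence, given $(z,\hat Y)$, the density of $v$ is proportional to

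$$|v^\dagger\mathrm{adj}(\hat Y)v|^2\,e^{-\frac Nt\|A_zv\|^2}. \tag{S2}$$

For the left eigenvector, return to (S1) and fix $(z,v)$. Let $Y_0$ and $A_0$ be the $N\times(N-1)$ restrictions of $Y$ and $A_z$ to $v^\perp$. Then

$$|\det Y'|=|u^\dagger v|\,|\det[u,Y_0]| .$$

Lebesgue measure $dY_0$ disintegrates as a constant times $\delta(Y_0^\dagger u)\,|\det[u,Y_0]|^2\,du\,dY_0$. To check this at $u=e_1$, write the first row of $Y_0$ as $\xi^\dagger$ times the remaining square block and change variables to $\xi$. Unitary invariance gives the general case.

Restore the missing row by setting $\check Y=Y+uy^\dagger$, where now $y\in v^\perp$ is Gaussian with mean $A_0^\dagger u$ and covariance $t/N$. Then $Y=(1-uu^\dagger)\check Y$. Given $(z,v,\check Y)$, the density of $u$ is proportional to

$$|u^\dagger v|^2\,|\det[u,\check Y_0]|^4\,e^{-\frac Nt\|A_0^\dagger u\|^2}. \tag{S3}$$

#### B. Comparison with a Gaussian vector

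Concentration for spherical measures arising from Schur decompositions was used by Maltsev and Osman [20]. We need a version that is uniform in a polynomial weight.

**Lemma 1.** *Suppose $C^{-1}\le\Sigma\le C$ and $\mathrm{tr}\,\Sigma=1+O(1/N)$. Let $\Pi\ne0$ be a homogeneous polynomial in $(x,\bar x)$ of degree $d\le5$. Let $x$ have density proportional to $|\Pi(x)|^2e^{-Nx^\dagger\Sigma^{-1}x}$ on the unit sphere. Then, uniformly in $\Pi$, in deterministic matrices $Q$ and in deterministic unit vectors $r$,*

$$x^\dagger Qx-\mathrm{tr}\,\Sigma Q\prec\frac{\|Q\|_F}{N},\qquad r^\dagger x\prec N^{-1/2},\qquad \mathbb E\,\big(N|r^\dagger x|^2\big)^{-1/2}\le C'. \tag{S4}$$

*Proof.* Let $g$ be a centered complex Gaussian vector with covariance $\Sigma/N$. Its direction has density proportional to $(x^\dagger\Sigma^{-1}x)^{-N}$. Relative to this law, $x$ has density $\Phi/\mathbb E\Phi$, where

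$$\Phi=|\Pi(g)|^2\,\|g\|^{-2d}\,(se^{1-s})^N,\qquad s=\frac{g^\dagger\Sigma^{-1}g}{\|g\|^2}.$$

Normalize $\mathbb E|\Pi(g)|^2=1$. Gaussian hypercontractivity bounds every fixed moment of $\Pi(g)$. Fixed negative moments of $\|g\|$ are bounded for large $N$, and $se^{1-s}\le1$. Therefore $\mathbb E\Phi^4\le C$.

By Chebyshev's inequality, the event $|s-1|+|\|g\|^2-1|\le L/\sqrt N$ has probability at least $1-C/L^2$. For a large fixed $L$, Cauchy–Schwarz shows that it carries at least half of $\mathbb E|\Pi(g)|^2$. On this event $(se^{1-s})^N\ge e^{-L^2}$, so $\mathbb E\Phi\ge c$.

The relative density is thus bounded in $L^4$. For $g/\|g\|$, the first two estimates in (S4) are standard Gaussian tail bounds, and $\mathbb E|\sqrt N\,r^\dagger g/\|g\||^{-4/3}\le C$. Hölder's inequality gives all three claims for $x$. ∎

Define $w_N,h_N,\tilde h_N$ by (2) with $(A,\mathrm{tr})$ in place of $(a,\varphi)$. By polynomial approximation and monotonicity, $w_N\to w$ uniformly on $\mathcal K$. The traces appearing in (3) converge uniformly as well.

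Adding a multiple of $\|x\|^2$ to the exponent does not change a measure on the sphere. Lemma 1 therefore applies to (S2) with $\Sigma=th_N$. It applies to (S3) with $\Sigma=t(A_0A_0^\dagger+w_N)^{-1}$, which differs from $t\tilde h_N$ by a bounded matrix of rank one.

#### C. Estimates for one eigenvalue

Write $R_1=\epsilon H$, $R_2=\epsilon\tilde H$ and $R_3=\tilde HY$, viewed as functions $R_j(Y,\epsilon)$. Up to phases, these are blocks of the resolvent of the Hermitization of $Y$.

We use the averaged single-resolvent local law of Ref. [8]. In our notation it reads as follows. Fix a deterministic $z$ for which $\|A_z\|$ is bounded and $w_N$ is bounded below; the latter condition places zero in the bulk of the Hermitization. Let $\omega>0$ solve $\omega=\epsilon+t\omega\,\mathrm{tr}(A_z^\dagger A_z+\omega^2)^{-1}$. Then, for bounded deterministic $Q$,

$$\mathrm{tr}\,Q\,[R_j(J_t-z,\epsilon)-R_j(A_z,\omega)]\prec\frac1{N\epsilon}. \tag{S5}$$

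On $\mathcal K$ we have $\omega^2=w_N+O(\epsilon)$. Our test matrices are $1$, $h_N$, $\tilde h_N$ and $A_z^\dagger\tilde h_N$. All quantities in (S5) are then Lipschitz in $z$ with constants polynomial in $N$. A union bound over a fine net makes (S5) simultaneous in $z$, so it applies at a random eigenvalue.

Each $R_j$ has norm at most $1/\epsilon$, and $\mathrm{tr}\,R_j^\dagger R_j\le\mathrm{tr}\,H$. A rank-one change of $Y$ changes $R_j$ by rank at most two. Hence (S5) also holds for the matrices $\hat R_j$ and $\check R_j$ built from $\hat Y$ and $\check Y$. For these matrices, the error in the first estimate of (S4) is $\prec(N\epsilon)^{-1/2}$.

**Lemma 2.** *With overwhelming probability,*

$$\epsilon\,\mathrm{tr}\,H=\frac{\sqrt w}{t}+o(1),\qquad \epsilon\,v^\dagger\tilde Hv=\frac{\sqrt w}{tD}+o(1). \tag{S6}$$

*Moreover,*

$$q\prec1,\qquad v^\dagger\tilde HYA_z^\dagger u\prec(N\epsilon)^{-1/2},\qquad \mathbb E\big[1_{\mathcal K}\,q^{-3/2}\big]\le C. \tag{S7}$$

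*Proof.* The first relation in (S6) is (S5) with $Q=1$. For the second, use $YY^\dagger=\hat Y\hat Y^\dagger-\hat Yvv^\dagger\hat Y^\dagger$. The Sherman–Morrison formula gives

$$\epsilon\,v^\dagger\tilde Hv=v^\dagger\hat R_2v+\frac{|v^\dagger\hat R_3v|^2}{v^\dagger\hat R_1v}.$$

Apply Lemma 1 to (S2), and then (S5). Up to $o(1)$, the right-hand side is

$$t\sqrt w\,\varphi(h\tilde h)+\frac{t\,|\varphi(a_zh^2)|^2}{\sqrt w\,\varphi(h^2)}=\frac{\pi t\rho}{\sqrt w}=\frac{\sqrt w}{tD}.$$

For (S7), condition on $(z,v,\check Y)$. Lemma 1 applied to (S3) gives $q\prec1$.

Let $\nu$ be the probability measure obtained by deleting the factor $|u^\dagger v|^2$ from (S3). Lemma 1 gives $\nu(q^{-1/2})\le C$, so $\nu(q)\ge C^{-2}$ by Jensen's inequality. The conditional mean of $q^{-3/2}$ equals $\nu(q^{-1/2})/\nu(q)$ and is therefore bounded.

Finally put $G=(\check Y\check Y^\dagger+\epsilon^2)^{-1}$. The Schur complement formula gives

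$$\tilde H=G-\frac{Guu^\dagger G}{u^\dagger Gu}+\frac{uu^\dagger}{\epsilon^2},$$

and consequently

$$v^\dagger\tilde HYA_z^\dagger u=v^\dagger G\check YA_z^\dagger u-\frac{u^\dagger G\check YA_z^\dagger u}{u^\dagger Gu}\;v^\dagger Gu. \tag{S8}$$

By (S4) and (S5), w.o.p. $u^\dagger Gu\ge c/\epsilon$ and $|u^\dagger G\check YA_z^\dagger u|\le C$. The ratio in (S8) is therefore $O(\epsilon)$. The linear estimate in (S4) gives

$$|v^\dagger G\check YA_z^\dagger u|^2+\epsilon^2|v^\dagger Gu|^2\prec\frac{v^\dagger Gv}{N}. \tag{S9}$$

We also have $v^\dagger Gv\le v^\dagger\tilde Hv+|v^\dagger Gu|^2/u^\dagger Gu$. By (S9), the last term is $\prec v^\dagger Gv/(N\epsilon)$ and can be absorbed. Thus $v^\dagger Gv\le C/\epsilon$ by (S6). Substituting this into (S9) and (S8) completes the proof. ∎

#### D. Estimates for two eigenvalues

**Lemma 3.** *At a fixed time, simultaneously for all pairs of distinct eigenvalues with $(t,z_2)\in\mathcal K$,*

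$$|z_1-z_2|\,|v_1^\dagger v_2|\prec N^{-1/2},\qquad \frac{N}{\|P_1-P_2\|_F^2}\prec1. \tag{S10}$$

*Proof.* It suffices to treat a uniformly chosen ordered pair. In an orthonormal basis beginning with $v_1$,

$$J_t=\begin{pmatrix}z_1&y^\dagger\\0&J'\end{pmatrix}.$$

Given $(z_1,v_1)$, Eq. (S1) shows that $y$ and $J'$ are independent. It also shows that $J'$ has a Gaussian law multiplied by $|\det(J'-z_1)|^2$.

The number $z_2$ is a uniformly chosen eigenvalue of $J'$. Let $v'$ and $u'$ be its unit eigenvectors for $J'$. The first row of the eigenvalue equation and the lower right block of $P_1-P_2$ give

$$|z_1-z_2|\,|v_1^\dagger v_2|\le|y^\dagger v'|,\qquad \|P_1-P_2\|_F^2\ge|u'^\dagger v'|^{-2}.$$

Repeat Sec. S-I A for $J'$. In either resampling, with $x=v'$ or $x=u'$, the extra determinant has the form $\det(M-Lxx^\dagger)$ or $\det(M-xx^\dagger L)$. The matrices $M$ and $L$ are fixed by the conditioning. On the sphere, this determinant is a homogeneous polynomial of degree two.

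The total degrees are therefore four and five. Compression changes $A$ by bounded rank, so the normalized trace of $\Sigma$ is still $1+O(1/N)$. Lemma 1 in dimension $N-1$ gives $y^\dagger v'\prec N^{-1/2}\|y\|$ and $u'^\dagger v'\prec N^{-1/2}$. Finally, $\|y\|\le\|J_t\|$. ∎

### S-II. Time averages along a trajectory

#### A. Forward and backward martingales

Choose one of the $N$ trajectories uniformly, independently of $B$, and call it $z(t)$. Let $V(t,J,z)$ be a smooth matrix-valued function, defined when $z$ is a simple eigenvalue of $J$. Locally $z$ is a holomorphic function of $J$. Using Wirtinger derivatives, set

$$\mathrm{div}\,V=\sum_{a,b}\frac{\partial V_{ab}}{\partial J_{ab}},\qquad \mathrm{Div}\,V=\mathrm{div}\,V-\frac Nt\,\mathrm{Tr}\,(J-A)^\dagger V .$$

**Lemma 4.** *For a fixed interval $I=[s,s']\subset(0,\infty)$ and $\lambda,\mu>0$, with probability at least $1-8e^{-\lambda\mu}$,*

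$$\Big|\int_I\mathrm{Div}\,V\,dt\Big|\le2\lambda+2\mu\int_IN\|V\|_F^2\,dt. \tag{S11}$$

*Proof.* We adapt the decomposition of Ref. [14] to a labelled eigenvalue. Put $\beta_t=B_t-\int_0^tB_r\,dr/r$. A covariance computation shows that $\beta$ has the same law as $B$, and that $(\beta_r)_{r\le t}$ is independent of $(B_r)_{r\ge t}$.

At any fixed time, the lexicographic rank of the chosen eigenvalue is uniform and independent of the entire path $B$. Add its rank at time $s$ to the forward filtration of $B$, and its rank at time $s'$ to the backward filtration. Then $V_t=V(t,J_t,z(t))$ is continuous and adapted to both. The increments of $B$ form a forward Brownian motion, and those of $\beta$ form a backward one.

Consider Riemann sums for $N\int\mathrm{Tr}(dB^\dagger V)$. With left endpoints they converge to a forward Itô integral $M^+$. With right endpoints they converge to

$$M^-+\int_I\frac Nt\,\mathrm{Tr}\,B_t^\dagger V_t\,dt,$$

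where $M^-$ is a backward Itô integral against $\beta$. By Itô's formula, the difference of the two sums converges to $\int_I\mathrm{div}\,V\,dt$. Hence

$$\int_I\mathrm{Div}\,V\,dt=M^--M^+,\qquad [M^\pm,\overline{M^\pm}]=\int_IN\|V\|_F^2\,dt .$$

The exponential martingale inequality, applied to real and imaginary parts, gives $\mathbb P(|M|>\lambda+\mu[M,\bar M])\le4e^{-\lambda\mu}$ for each integral. ∎

#### B. The vector field

Write $P=v\ell^\dagger$ with $\ell=u/(v^\dagger u)$, so that $\ell^\dagger v=1$ and $\|\ell\|^2=\mathcal O$. Define

$$\Xi=P^\dagger\tilde HY=\ell v^\dagger\tilde HY .$$

The matrices $P^\dagger$ and $Y^\dagger$ are antiholomorphic in $J$. The holomorphic derivative of $z$ in a direction $\Delta$ is $\mathrm{Tr}\,P\Delta$. Therefore

$$\partial_\Delta\Xi=\epsilon^2P^\dagger\tilde H\,(\Delta-\mathrm{Tr}\,P\Delta)\,H .$$

Take the trace of this linear map of $\Delta$, using $\tilde H\ell=\epsilon^{-2}\ell$ and $Hv=\epsilon^{-2}v$. The result is

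$$\mathrm{div}\,\Xi=\epsilon^2\,\mathrm{Tr}(P^\dagger\tilde H)\,\mathrm{Tr}\,H-\epsilon^2\,\mathrm{Tr}(PP^\dagger\tilde HH)=\mathrm{Tr}\,H-\mathcal O\,v^\dagger\tilde Hv,$$

which is Eq. (8).

Since $\Xi v=0$, moving in the direction $\Xi$ changes neither $z$ nor $v$. Differentiating $\ell^\dagger Y=0$ and $\ell^\dagger v=1$ gives

$$\partial_\Xi\ell^\dagger=-\mathcal O\,\big[v^\dagger\tilde H-(v^\dagger\tilde Hv)\,\ell^\dagger\big].$$

As $\ell$ is antiholomorphic, $\partial_\Xi\mathcal O=(\partial_\Xi\ell^\dagger)\ell$. It follows that

$$\partial_\Xi q=-Nb,\qquad b=v^\dagger\tilde Hv-\frac{q}{N\epsilon^2}\in[0,\epsilon^{-2}].$$

Now let $V=(\epsilon/N)f(t,z,q)\,\Xi$ with $f$ real and smooth. Using $J-A=Y-A_z$ and $Y^\dagger\ell=0$, we obtain

$$\mathrm{Div}\,V=f\,\epsilon\,\mathrm{tr}\,H-\frac fq\,\epsilon\,v^\dagger\tilde Hv-\epsilon b\,\partial_qf+\frac{\epsilon f}{t}\,v^\dagger\tilde HYA_z^\dagger\ell, \tag{S12}$$

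$$N\|V\|_F^2\le\frac{\epsilon^2f^2}{q}\,v^\dagger\tilde Hv. \tag{S13}$$

#### C. Proof of Theorem 1

Let $\psi$ solve Stein's equation for the gamma density $p$,

$$\partial_q\psi+(1/q-D)\,\psi=F-\bar F .$$

For $F=1/q$ take $\psi=1$. For bounded $F$ take

$$\psi=\frac1p\int_0^q(F-\bar F)\,p\,dq'=-\frac1p\int_q^\infty(F-\bar F)\,p\,dq' .$$

In the second case $|\psi|\le C\min(q,1)$ on $\mathcal K=\mathrm{supp}\,\chi$. Thus $\psi$ and $\partial_q\psi$ are bounded in both cases. Choose $f=-\chi\psi\,tD/\sqrt w$.

By Lemma 2, the last term of (S12) is $\prec\chi\sqrt{\epsilon/q}$. The same lemma shows that $\epsilon b$ and $\epsilon v^\dagger\tilde Hv$ differ by $o(1)$. Hence, at each fixed time, w.o.p.

$$\mathrm{Div}\,V=\chi\,(F-\bar F)+o(1)\,\chi\,(1+1/q),\qquad N\|V\|_F^2\le C\epsilon\,\chi/q. \tag{S14}$$

We next bound the contribution of the times at which (S14) fails. At all times, $|\mathrm{Div}\,V|$, $\chi|F-\bar F|$ and $N\|V\|_F^2/\epsilon$ are at most $N^C\chi(1+1/q)$. By Hölder's inequality and the moment bound in (S7), their integrals over the exceptional times have expectation $O(N^{-m})$ for every $m$. These integrals are therefore at most $1/N$ w.o.p.

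Take an interval $I$ of length $\tau=N^{-1+\alpha/2}$. Apply Lemma 4 with $\lambda=\tau N^{-\alpha/16}$ and $\mu=N^{-\alpha/16}/\epsilon$, so that $\lambda\mu=N^{\alpha/8}$. Then w.o.p.

$$\Big|\int_I\chi\,(F-\bar F)\,dt\Big|\le o(1)\Big(\tau+\int_I\frac\chi q\,dt\Big). \tag{S15}$$

For $F=1/q$, this inequality implies $\int_I\chi/q\,dt\le C\tau$. Its right-hand side is therefore $o(\tau)$ for every admissible $F$.

A union bound covers all $N$ trajectories and all intervals of a grid of mesh $\tau$ that meet the time support of $\chi$. Any interval of length at least $N^{-1+\alpha}$ consists of grid intervals and two end pieces. The end pieces contribute $O(\tau)$. This proves (4). ∎

#### D. Decoupling of distinct trajectories

We prove the second relation in (A1) for the pair $z_1,z_2$. Let $I=[t_0,t_0+\tau]$ with $N^{-1+\alpha}\le\tau\le C$. Put $d=z_1-z_2$ and $r=N^{-1/2+\alpha/8}$. By (1), the bracket of $d$ grows at the rate $\|P_1-P_2\|_F^2/N$. Itô's formula for $\log(|d|^2+r^2)$ gives

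$$\mathbb E\int_I1_{\{|d|\le r\}}\frac{\|P_1-P_2\|_F^2}{N}\,dt\le4r^2\,\mathbb E\log\Big(1+\frac{|d(t_0+\tau)|^2}{r^2}\Big)\le Cr^2\log N .$$

Let $\mathcal T$ be the set of times in $I$ at which $\chi_2>0$ and either $|d|\le r$ or one of the bounds (S10) fails with the factor $N^{\alpha/16}$. Lemma 3 and the last display give

$$\mathbb E|\mathcal T|\le CN^{\alpha/16}r^2\log N+O(N^{-1})=o(\tau).$$

We always have $|\mathcal O_{12}|/N\le|v_1^\dagger v_2|\,(1/q_1+1/q_2)$. Outside $\mathcal T$, wherever $\chi_2>0$, the first factor is at most $N^{-\alpha/16}$. These times contribute $o(\tau)$ by Theorem 1.

On $\mathcal T$, use the bounded function $F_L=L/(1+Lq)\le1/q$. For $j=1,2$,

$$\int_{\mathcal T}\frac{\chi_j}{q_j}\,dt\le L|\mathcal T|+\int_I\chi_j\Big(\frac1{q_j}-F_L(q_j)\Big)dt .$$

By Theorem 1, the last integral is at most $\tau[\sup_{\mathcal K}(D-\bar F_L)+o(1)]$ with probability tending to one. Let $N\to\infty$ and then $L\to\infty$. ∎

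#### E. Conditioning on the starting point

Let $\rho_N$ be the density of the uniformly chosen eigenvalue at time $t_0$. Let $\mathcal E$ be an event determined by $Y=J_{t_0}-z(t_0)$ and the later increments of $B$. Put

$$\phi(\zeta)=\rho_N(\zeta)\,\mathbb P(\mathcal E\mid z(t_0)=\zeta),$$

with the conditional law defined by (S1). In that formula $z$ enters only through the Gaussian factor. Since $\cosh\ge1$,

$$\phi(\zeta)\le\tfrac12e^{1/t_0}\,[\phi(\zeta+\xi)+\phi(\zeta-\xi)]\qquad\text{for }|\xi|\le1/N .$$

Averaging over $\xi$ gives

$$\phi(\zeta)\le CN^2\,\mathbb P\big(\mathcal E,\ |z(t_0)-\zeta|\le1/N\big). \tag{S16}$$

Take for $\mathcal E$ the failure of (4), on some interval in $[t_0,\infty)$, for the translated trajectory $\zeta+z(t)-z(t_0)$. A translation by at most $1/N$ leaves $q$ unchanged and changes $\chi$ and $\chi\bar F$ by $O(1/N)$. By Theorem 1, applied to $\chi$ and to a larger cutoff, the right-hand side of (S16) is $O(N^{-m})$ for every $m$.

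If $\rho_N(\zeta)\ge N^{-C}$, Eq. (4) therefore holds w.o.p. for the chosen trajectory under the conditional law. The conditioning does not affect the later Brownian increments, so the End Matter argument applies with $k=1$. For $A=0$, the exact Ginibre density gives $\rho_N(\zeta)\to1/(\pi t_0)$. This proves Theorem 2(c). ∎
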